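# Cubic lifespan for two-dimensional gravity–capillary water waves with arbitrary vorticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the free boundary Euler equations with surface tension in a periodic two-dimensional channel. We prove that smooth data of size $\varepsilon$, with an arbitrary vorticity distribution of size $\varepsilon$, give smooth solutions for times of order $\varepsilon^{-2}$. This holds for all values of gravity, surface tension and depth. No derivative of the vorticity is assumed small, and the vorticity may reach the free surface. On this time scale the vorticity gradient can grow to $\exp\exp(c/\varepsilon)$.

## 1. Introduction

Fix $g\ge0$, $\sigma>0$ and $d>0$, and let $\mathbb T=\mathbb R/2\pi\mathbb Z$. The fluid occupies
$$\Omega_t=\{(x,y):x\in\mathbb T,\ -d<y<\eta(t,x)\},\qquad \int_{\mathbb T}\eta\,dx=0 .$$
Let $\Gamma$ be the graph of $\eta$, $\mathbf n=(-\eta_x,1)$, and $D_t=\partial_t+v\cdot\nabla$. With $P$ equal to the pressure plus $gy$, the equations are
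$$
\begin{gathered}
D_tv=-\nabla P,\quad \operatorname{div}v=0\ \text{ in }\Omega_t,\qquad v_2=0\ \text{ on }y=-d,\\
\eta_t=v\cdot\mathbf n,\qquad P=F:=g\eta-\sigma\partial_x\frac{\eta_x}{\sqrt{1+\eta_x^2}}\quad\text{on }\Gamma .
\end{gathered}\tag{1.1}
$$
The vorticity $\omega=\partial_xv_2-\partial_yv_1$ satisfies $D_t\omega=0$. Initial velocities are always divergence free and tangent to the bottom.

We use the standard local theory: smooth data give a unique smooth solution for a short time. See [CS, SZ], and [LZ, HLY] for the periodic flat-bottom formulation.

### Previous results

For data of size $\varepsilon$, the time scale of the local theory is $\varepsilon^{-1}$. Much longer lifespans are known when the vorticity is special.

- **Zero vorticity.** The lifespan $\varepsilon^{-2}$ is due to Ifrim–Tataru [IT1] for deep capillary waves, and to Berti–Feola–Franzoi [BFF] for all values of the parameters. Berti–Delort [BD] proved almost global existence for even data and almost all parameters.
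- **Constant vorticity.** Ifrim–Tataru [IT2] obtained $\varepsilon^{-2}$ for gravity waves. Berti–Maspero–Murgante [BMM] proved almost global existence for almost every $\sigma$.
- **Point vortices.** Su [Su] obtained $\varepsilon^{-2}$ for gravity waves with a vortex pair that moves away from the surface. See [PV] for a global result.

For general vorticity, Ginsberg–Pusateri [GP] reached times almost of the order of the inverse size of the vorticity. Their result concerns three-dimensional gravity waves whose vorticity vanishes on the surface. To my knowledge, no lifespan $\varepsilon^{-1-\alpha}$ with $\alpha>0$ was known for general vorticity of size $\varepsilon$.

There is an obstruction to the usual methods. Hu–Luo–Yao [HLY] found a smooth $v_*$ such that, for $g=0$, $\eta_0=0$, $v_0=\varepsilon v_*$ and small $\varepsilon$,
$$\|\nabla\omega(t)\|_{L^\infty}\ge\varepsilon\exp(c_1\exp(c_2\varepsilon t))\tag{1.2}$$
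as long as the solution exists. Tu [Tu] extended this to the line, with gravity. Thus high Sobolev norms become large by time $O(\varepsilon^{-1}\log\log\varepsilon^{-1})$, unless a singularity forms first. Both papers leave that alternative open.

### Results

Write $|f|_\rho=\|f\|_{H^\rho(\mathbb T)}$.

**Theorem 1.** *There are $\varepsilon_0,c_0,C_0>0$, depending only on $g,\sigma,d$, with the following property. If smooth data satisfy*
$$|\eta_0|_{3.1}+|v_0\cdot\mathbf n|_{1.6}+\|v_0\|_{L^2}+\|\omega_0\|_{L^{100}}\le\varepsilon\le\varepsilon_0,\tag{1.3}$$
*then the solution of (1.1) exists and is smooth for $|t|\le c_0\varepsilon^{-2}$. On this interval,*
$$|\eta(t)|_{3.1}+|\eta_t(t)|_{1.6}+\|v(t)\|_{W^{1,100}(\Omega_t)}\le C_0\varepsilon .\tag{1.4}$$

The numerical exponents are chosen for convenience.

**Corollary 2.**

1. *The solutions of Hu–Luo–Yao are smooth up to a time $T\approx\varepsilon^{-2}$, and $\|\nabla\omega(T)\|_{L^\infty}\ge\exp\exp(c/\varepsilon)$ for small $\varepsilon$.*
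2. *Let $g=0$ and $\eta_0=0$, and let $v_0$ be smooth, of any size. For large $\sigma$ the lifespan is at least $c(v_0,d)\sqrt\sigma$.*
3. *Nonsmooth data satisfying (1.3), such as vortex patches touching the surface, have a solution for $|t|\le c\varepsilon^{-2}$. It satisfies (1.1) almost everywhere, and (1.4) with a larger constant.*

The limit $\sigma\to\infty$ was studied by Disconzi–Ebin [DE]. Uniqueness is not claimed in part 3.

### Method

The starting point is an idea of Wang–Zhang–Zhao–Zheng [WZZZ]. In their low regularity theory, the vorticity forces the surface equation by a term that is too rough for the energy estimate. They observe that differentiating this term along the flow costs nothing, and they integrate it by parts in time.

We use this idea for both regularity and size.

- In Section 4, the rough vortical forcing is differentiated along the flow. Section 5 then absorbs it into the unknown.
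- The linear action of the current on the waves is an exactly skew operator $J$ (Section 3). We build the energy from a generator that contains $J$, so only $\partial_tJ$ appears. Since $D_t\omega=0$, its vortical part gains a factor $\varepsilon$.

The remaining cubic terms involve only the surface. We remove them by a normal form correction of the energy, in the spirit of [Sh, HITW]. As in [BFF], a conservation law deals with the finitely many resonances.

## 2. Preliminaries

Put $w=\eta_t$ and $V=v_1|_\Gamma$. In Sections 2–6 we consider a smooth solution on a time interval where
$$|\eta|_{3.1}+|w|_{1.6}+\|v\|_{L^2}+\|\omega\|_{L^{100}}\le\delta,\tag{2.1}$$
with $\delta$ a small constant. Implicit constants depend only on $g,\sigma,d$ and displayed exponents.

We write $O_\rho(\delta^k)$ for a function with $H^\rho$ norm $\lesssim\delta^k$. The $L^2(\mathbb T)$ pairing is $\langle\cdot,\cdot\rangle$, and boundary integrals are taken with respect to $dx$. The projection $\Pi$ removes the mean, and $H^\rho_0=\Pi H^\rho$. A dot on an operator or form denotes its time derivative.

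Let $T_bf=\sum_jS_{j-3}b\,\Delta_jf$ be Bony's paraproduct, and let $C^\rho$ denote the Hölder–Zygmund spaces. We use the standard symbolic calculus [M] and the following Littlewood–Paley facts [BCD].

The space $C^{0.95}$ embeds in $H^{0.9}$ and multiplies $H^\rho$ for $|\rho|\le0.9$. The operator $T_b$ has order $0$ if $b\in L^\infty$, and order $0.6$ if $b\in H^{-0.1}\subset C^{-0.6}$. If $\|b\|_{C^{0.95}}\le1$, then
$$
\begin{gathered}
|bf-T_bf|_{0.5}\lesssim|f|_{-0.4},\qquad |fb_x-T_fb_x|_{0.5}\lesssim|f|_{0.6},\\
|T_fb_x|_{-1}\lesssim|f|_{-0.9},\qquad |\langle b_x,f_1f_2\rangle|\lesssim|f_1|_{1/4}|f_2|_{1/4}.
\end{gathered}\tag{2.2}
$$

Let $\mathcal E\chi$ be the harmonic function in $\Omega_t$ that equals $\chi$ on $\Gamma$ and has zero normal derivative on the bottom. Define
$$G\chi=\mathbf n\cdot\nabla\mathcal E\chi|_\Gamma,\qquad M=G^{-1}\Pi,$$
where $M$ takes mean-zero values. At $\eta=0$ these operators are $G_0=|D|\tanh(d|D|)$ and $M_0$. For $h=\mathcal E\chi$,
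$$h_x|_\Gamma=\frac{\chi_x-\eta_xG\chi}{1+\eta_x^2},\qquad h_y|_\Gamma=\frac{G\chi+\eta_x\chi_x}{1+\eta_x^2}.\tag{2.3}$$

**Lemma 3.** *Let $r>3/2$ and $1-r\le\rho\le r$. The operators $G:H^\rho\to H^{\rho-1}$ and $M:H^{\rho-1}\to H^\rho$ depend analytically on $\eta$ in a small ball of $H^r$.*

*Proof.* This is classical; we recall the argument. Flatten the domain by $y=z+(1+z/d)e^{z|D|}\eta$. Laplace's equation becomes $\operatorname{div}(\mathbf A\nabla h)=0$, and $G\chi$ is the conormal derivative at $z=0$. The matrix $\mathbf A-I$ vanishes at $\eta=0$ and is analytic with values in the algebra $H^{r-1/2}$ of the strip. A Neumann series gives the case $\rho=r$. Symmetry of $G$ gives $\rho=1-r$, and interpolation gives the rest. Finally, $G_0:H_0^\rho\to H_0^{\rho-1}$ is invertible. ∎

Taking $r=1.6$, we obtain
$$\dot G=G'(0)[w]+O(\delta^2),\qquad \dot M=O(\delta)\tag{2.4}$$
in the corresponding operator norms, for $-0.6\le\rho\le1.6$. The classical formula
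$$\langle G'(0)[w]\chi_1,\chi_2\rangle=\int w\,(\chi_{1,x}\chi_{2,x}-G_0\chi_1\,G_0\chi_2)$$
also follows from (3.5) below.

For nonzero integers with $k_1+k_2+k_3=0$, let $k_{\min}$ and $k_{\max}$ be the least and greatest of the $|k_i|$. If $w$ has frequency $k_1$, the symbol of this trilinear form satisfies
$$|k_2k_3+G_0(k_2)G_0(k_3)|\lesssim_\ell|k_2||k_3|\,(|k_1|/k_{\max})^\ell\quad\text{for every }\ell\ge0.\tag{2.5}$$
This is trivial if $|k_1|\ge k_{\max}/2$. Otherwise $k_2k_3<0$ and $|k_2|,|k_3|\ge k_{\max}/2$, so the left side is exponentially small.

**Lemma 4.** *(a) Let $j\in\{0,1,2\}$, $1\le r\le\infty$ and $-1\le\rho\le2$. Then*
$$\|\nabla^j\mathcal E\chi\|_{L^r}\lesssim|\chi|_\rho\qquad\text{if }\ \rho>j-\tfrac1r+\big(\tfrac12-\tfrac1r\big)_+ .$$

*(b) We have $|(G-|D|)\chi|_{0.1}\lesssim|\chi|_{0.6}$. For integers $n\ge2$,*
$$|(G-|D|)\chi|_{n-1/2}\lesssim_n(1+|\eta|_{n+1})|\chi|_1 .$$

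*Proof.* The function $x+\mathcal EM\eta_x$ has zero Neumann data on both boundaries. It is the real part of a conformal map of $\Omega_t$ onto a flat periodic strip of depth $d_*\approx d$. Since $\eta$ is small in $C^{2.6}$, the Kellogg–Warschawski theorem bounds this map and its inverse in $C^{2.5}$. Its boundary value is $\alpha=x+M\eta_x$.

(a) In a flat strip, Bernstein's inequality and the vertical decay of the Poisson kernel bound the contribution of the $i$-th dyadic block by
$$2^{i(j-1/r+(1/2-1/r)_+)}|\Delta_i\chi|_0 .$$
Sum over $i$. Then use that composition with $\alpha^{-1}$ is bounded on $H^\rho$ for $-1\le\rho\le2$.

(b) The map $\eta\mapsto M\eta_x$ is analytic near $0$ in $H^2$ and commutes with translations. Differentiate it $n-1$ times along translations and use
$$|\partial_x^i\eta|_2\lesssim|\eta|_2^{1-i/(n-1)}|\eta|_{n+1}^{i/(n-1)}.$$
This gives $|\alpha-x|_{n+1}\lesssim_n|\eta|_{n+1}$.

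The kernel of $|D|^{-1}\tanh(d_*|D|)$ is $-\pi^{-1}\log|e^{ix}-e^{ix'}|$ plus a smooth function $\mathsf s(x-x')$. Conformal invariance of the Dirichlet integral therefore gives
$$\langle(G-|D|)\chi_1,\chi_2\rangle=\iint\mathsf k(x,x')\,\chi_1'(x)\chi_2'(x')\,dx\,dx',$$
where
$$\mathsf k=-\frac1\pi\log\left|\frac{e^{i\alpha(x)}-e^{i\alpha(x')}}{e^{ix}-e^{ix'}}\right|+\mathsf s(\alpha(x)-\alpha(x')).$$

The map $u\mapsto(u(x)-u(x'))/(e^{ix}-e^{ix'})$ sends $e^{ikx}$ to a sum of $|k|$ characters with frequencies $O(|k|)$. These sums are orthogonal for different $k$. Hence the map is bounded from $H^{r+1/2}(\mathbb T)$ to $H^r(\mathbb T^2)$ for $r\ge0$.

The quotient inside the logarithm is thus uniformly close to $1$. Moser's estimate gives
$$\|\mathsf k\|_{H^{n+1/2}(\mathbb T^2)}\lesssim_n1+|\eta|_{n+1}.$$
This proves the second bound. With $n=2$, the kernel pairs with $H^{-0.4}\otimes H^{-1.1}$, which proves the first. ∎

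Write $v=\nabla^\perp\Psi=(-\Psi_y,\Psi_x)$, with $\Psi=0$ on the bottom. Then $\Delta\Psi=\omega$ and $\partial_x(\Psi|_\Gamma)=w$. The mean of $\Psi|_\Gamma$ is $O(\|v\|_{L^2})$, so $\Psi|_\Gamma$ is $O(\delta)$ in $H^{2.6}\subset C^{2.1}$.

Split $P=\mathcal EF+q$, where
$$-\Delta q=\operatorname{tr}(\nabla v)^2,\qquad q|_\Gamma=0,\qquad q_y|_{y=-d}=0 .$$
Set $a=-\mathbf n\cdot\nabla q|_\Gamma$. Green's formula gives
$$\langle a,\chi\rangle=\int_\Omega\operatorname{tr}(\nabla v)^2\,\mathcal E\chi.\tag{2.6}$$

The $W^{2,r}$ elliptic estimates, Morrey's inequality and Lemma 4(a) yield
$$
\begin{gathered}
\|v\|_{W^{1,100}}+\|V\|_{C^{0.95}}+|F|_{1.1}+\|\nabla P\|_{L^4}+\|\nabla^2P\|_{L^{1.1}}\lesssim\delta,\\
\|q\|_{W^{2,50}}+\|\nabla q\|_{L^\infty}+\|a\|_{C^{0.95}}\lesssim\delta^2 .
\end{gathered}\tag{2.7}
$$

## 3. The surface equation

On $\Gamma$ we have $v=(V,w+V\eta_x)$ and $D_t=\partial_t+V\partial_x$. The normal component of Euler's equation is therefore
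$$w_t+GF+N=0,\qquad N:=2Vw_x+V^2\eta_{xx}-a=O_{0.6}(\delta^2).\tag{3.1}$$

Put
$$\vartheta=w_x+V\eta_{xx},\qquad \Sigma=\nabla v+\nabla v^{\mathsf T},\qquad K_0=g-\sigma\partial_x^2,\qquad p^\flat=-K_0\eta .$$
Then $\vartheta=O_{0.6}(\delta)$ and $F=-p^\flat+O_{1.1}(\delta^3)$. We have $q_x|_\Gamma=\eta_xa/(1+\eta_x^2)$. By (2.3), the horizontal component of Euler's equation gives
$$V_t=-P_x|_\Gamma-\tfrac12(V^2)_x=p^\flat_x-\tfrac12(V^2)_x+O_{0.1}(\delta^2).\tag{3.2}$$
In particular,
$$V_t=O_{-0.1}(\delta),\qquad (V^2)_t=O_{-0.1}(\delta^2),\qquad \vartheta_t=O_{-0.9}(\delta).\tag{3.3}$$

For a function $\phi$ on $\Omega_t$, define boundary functions $\mathfrak a[\phi]$ and $\mathfrak l[\phi]$ by
$$\langle\mathfrak a[\phi],\chi\rangle=\int_\Omega(\Sigma:\nabla^2\phi)\,\mathcal E\chi,\qquad \mathfrak l[\phi]=2\vartheta\,\phi_x|_\Gamma-\mathfrak a[\phi].$$
For mean-zero $f$, let
$$Lf=2Vf_x+\mathfrak l[\mathcal EMf].$$
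This is the derivative of $N$ when $\eta$ is fixed and $v$ varies in the direction $\nabla\mathcal EMf$.

**Lemma 5.** *On mean-zero functions, $ML=\dot M+J$, where $J$ is the skew operator given by*
$$\langle Jf_1,f_2\rangle=\int_\Omega\omega\,\{\phi_1,\phi_2\}+\int V\,(f_2\,\partial_xMf_1-f_1\,\partial_xMf_2).$$
*Here $\phi_i=\mathcal EMf_i$ and $\{\phi_1,\phi_2\}=\phi_{1,x}\phi_{2,y}-\phi_{1,y}\phi_{2,x}$.*

*Proof.* Let $h=\mathcal E\chi$. On $\Gamma$ we have $v\cdot\nabla=V(\partial_x+\eta_x\partial_y)+w\partial_y$. Hence
$$v\cdot\nabla h=V\chi_x+wh_y,\qquad \mathbf n\cdot(v\cdot\nabla v)=V\vartheta-wV_x .$$
Two integrations by parts and (2.6) give
$$\langle N,\chi\rangle=-\int_\Omega v\otimes v:\nabla^2h+\int w^2h_y .$$
This identity holds for every divergence-free $v$ tangent to the bottom, with $w=v\cdot\mathbf n$. Vary $v$ in the direction $\nabla\phi_1$ and take $\chi=Mf_2$:
$$\langle MLf_1,f_2\rangle=-2\int_\Omega v\cdot(\nabla^2\phi_2\,\nabla\phi_1)+2\int wf_1\phi_{2,y}.\tag{3.4}$$

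Write $\mathsf j=\{\phi_1,\phi_2\}$. Since the $\phi_i$ are harmonic,
$$2\nabla^2\phi_2\,\nabla\phi_1=\nabla(\nabla\phi_1\cdot\nabla\phi_2)+\nabla^\perp\mathsf j .$$
The symmetric part of (3.4) is therefore
$$\int w\,(f_1\phi_{2,y}+f_2\phi_{1,y}-\nabla\phi_1\cdot\nabla\phi_2)=\langle\dot Mf_1,f_2\rangle.\tag{3.5}$$
To verify this equality, differentiate $\mathbf n\cdot\nabla\phi_1|_\Gamma=f_1$ in time with $f_1$ fixed. This gives $\mathbf n\cdot\nabla\phi_{1,t}=\partial_x(w\phi_{1,x}|_\Gamma)$. Insert it in
$$\langle\dot Mf_1,f_2\rangle=\int f_2(\phi_{1,t}+w\phi_{1,y})$$
and use Green's formula.

Since $\mathsf j=0$ on the bottom, the skew part of (3.4) is
$$\int_\Omega\omega\,\mathsf j+\int\mathsf j\,(v_1+\eta_xv_2)+\int w(f_1\phi_{2,y}-f_2\phi_{1,y}).$$
On $\Gamma$ we have
$$
\begin{gathered}
v_1+\eta_xv_2=V(1+\eta_x^2)+w\eta_x,\qquad f_1\phi_{2,y}-f_2\phi_{1,y}=-\eta_x\mathsf j,\\
(1+\eta_x^2)\mathsf j=f_2\partial_xMf_1-f_1\partial_xMf_2 .
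\end{gathered}
$$
These identities give the formula for $J$. ∎

The next lemma shows that the vorticity does not appear in the linear part of $\dot J$.

**Lemma 6.** *We have $\|J\|_{H^1_0\to H_0^{1/2}}\lesssim\delta$, and*
$$\langle\dot Jf_1,f_2\rangle=\int p^\flat_x\,(f_2\,\partial_xM_0f_1-f_1\,\partial_xM_0f_2)+O(\delta^2)|f_1|_{1/4}|f_2|_{1/4}.$$
*The integral is $O(\delta)|f_1|_{1/4}|f_2|_{1/4}$.*

*Proof.* For the first claim, use $\|\nabla\phi_1\|_{L^\infty}\lesssim|f_1|_1$ and $\|\nabla\phi_2\|_{L^2}\lesssim|f_2|_{-1/2}$, together with the fact that $V$ multiplies $H^{1/2}$.

Now fix $f_i$ with $|f_i|_{1/4}=1$. Since $D_t\omega=0$ and $\operatorname{div}v=0$,
$$\frac d{dt}\int_\Omega\omega\{\phi_1,\phi_2\}=\int_\Omega\omega\,\big(\{D_t\phi_1,\phi_2\}+\{\phi_1,D_t\phi_2\}\big).$$
We have $\phi_{i,t}=\mathcal E(\dot Mf_i-w\phi_{i,y}|_\Gamma)$, and this boundary value is $O_{1/4}(\delta)$. Lemma 4(a) gives
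$$\|\nabla\phi_i\|_{L^7}+\|\nabla^2\phi_i\|_{L^{1.3}}\lesssim1,\qquad\|\nabla D_t\phi_i\|_{L^{1.3}}\lesssim\delta .$$
As $\frac1{100}+\frac17+\frac1{1.3}<1$, the interior contribution is $O(\delta^2)$.

For the boundary integral, use (2.4), (3.2), the last inequality in (2.2), $M-M_0=O(\delta)$, and $H^{1/4}\subset L^4$. ∎

## 4. The vortical forcing

**Proposition 7.** *There is a decomposition $N_t=Lw_t+V^2w_{xx}+Y_1+Y_2$ with*
$$|Y_1|_{0.1}+|Y_2|_{-1.4}+|\partial_tY_2|_{-1.4}\lesssim\delta^3 .$$

The energy estimate needs forcing in $H^{0.1}$, and we have no such bound for $Y_2$. The bound on $\partial_tY_2$ takes its place.

*Proof.* **The decomposition.** Fix $\chi$ and let $h=\mathcal E\chi$. The cube of a traceless $2\times2$ matrix is traceless, so
$$D_t\operatorname{tr}(\nabla v)^2=-\Sigma:\nabla^2P .$$
Also $D_th|_\Gamma=V\chi_x$. Differentiating (2.6) along the flow and using Green's formula gives
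$$\langle a_t,\chi\rangle=-\langle\mathfrak a[P],\chi\rangle+\langle a,V\chi_x\rangle+\int_\Omega\nabla q\cdot\nabla D_th .$$

Here $\int_\Omega\nabla q\cdot\nabla h_t=0$, because $h_t$ is harmonic with zero normal derivative on the bottom. Two integrations by parts give
$$\int_\Omega\partial_iq\,v_j\partial_i\partial_jh=-\int_\Omega q\,\partial_iv_j\,\partial_i\partial_jh=\int_\Omega\partial_jq\,\partial_iv_j\,\partial_ih .$$
The boundary terms vanish because $q=0$ on $\Gamma$ and $v_2=h_y=0$ on the bottom. Thus
$$a_t=-\mathfrak a[P]-(Va)_x+b,\qquad \langle b,\chi\rangle:=\int_\Omega\nabla q\cdot\Sigma\nabla h.\tag{4.1}$$

By (3.1), $-P=\mathcal EM(w_t+N)-q$. Substitute this, (3.2) and (4.1) into
$$N_t=2Vw_{xt}+V^2w_{xx}+2\vartheta V_t-a_t .$$
We obtain the decomposition with
$$Y_1=\mathfrak l[\mathcal EMN-q]-(\vartheta-T_\vartheta)(V^2)_x,\qquad Y_2=-T_\vartheta(V^2)_x+(Va)_x-b .$$

**The term $Y_1$.** Let $\phi=\mathcal EMN-q$ and $1/r=0.495$. Since $MN=O_{1.6}(\delta^2)$, Lemma 4(a) and (2.7) give
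$$\|\nabla^2\phi\|_{L^r}\lesssim\delta^2,\qquad\|h\|_{L^r}\lesssim|\chi|_{-0.1}.$$
As $\frac2r+\frac1{100}=1$, we get $\mathfrak a[\phi]=O_{0.1}(\delta^3)$. By (2.3), $\vartheta\phi_x|_\Gamma=O_{0.6}(\delta^3)$. The last term of $Y_1$ is covered by (2.2).

**The terms $Y_2$ and $a_t$.** By Lemma 4(a), $\|h\|_{L^{16}}+\|\nabla h\|_{L^{1.6}}\lesssim|\chi|_{0.4}$. Since $\frac1{16}+\frac1{100}+\frac1{1.1}<1$, the bounds (2.7) give
$$b=O_{-0.4}(\delta^3),\qquad Y_2=O_{-0.4}(\delta^3),\qquad a_t=O_{-0.4}(\delta^2).$$

**The term $\partial_tY_2$.** The bound on $a_t$ and (3.3) give $(Va)_{xt}=O_{-1.4}(\delta^3)$. By (2.2) and (3.3),
$$T_{\vartheta_t}(V^2)_x+T_\vartheta(V^2)_{xt}=O_{-1.1}(\delta^3).$$

It remains to bound $b_t$. Let $|\chi|_{1.4}=1$, so that $\|\nabla h\|_{L^{16}}+\|\nabla^2h\|_{L^{1.6}}\lesssim1$. We apply $D_t$ to each of the three factors in the integral defining $b$.

- Since $h_t=-\mathcal E(wh_y|_\Gamma)$ and $wh_y|_\Gamma=O_{0.4}(\delta)$, we have $\|D_t\nabla h\|_{L^{1.6}}\lesssim\delta$.
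- Since $D_t\Sigma=-2\nabla^2P+O(|\nabla v|^2)$, we have $\|D_t\Sigma\|_{L^{1.1}}\lesssim\delta$.
- The function $D_tq$ vanishes on $\Gamma$ and solves
$$-\operatorname{div}(\nabla D_tq-\Sigma\nabla q)=-\Sigma:\nabla^2P,$$
with $(\nabla D_tq-\Sigma\nabla q)_2=0$ on the bottom. The right side is $O(\delta^2)$ in $L^{1.08}$, which embeds in the dual of $H^1(\Omega)$. Testing with $D_tq$ gives $\|\nabla D_tq\|_{L^2}\lesssim\delta^2$. Hence $\|D_t\nabla q\|_{L^2}\lesssim\delta^2$.

Hölder's inequality now gives $|\langle b_t,\chi\rangle|\lesssim\delta^3$. ∎

## 5. A system with skew-adjoint generator

Let $c=(1+\eta_x^2)^{-3/2}$, so that $F_t=(g-\sigma\partial_xc\,\partial_x)w$. On mean-zero functions define the symmetric operators
$$K_1=-\tfrac12\Pi\big(T_{V^2}|D|+(T_{V^2}|D|)^*\big),\qquad K=g-\sigma\partial_xc\,\partial_x+K_1 .$$
We have $c-1=O_{2.1}(\delta^2)$ and $c_t=O_{0.6}(\delta^2)$. Together with (3.3), this gives, in the norm of operators $H^\rho_0\to H_0^{\rho-2}$,
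$$K-K_0=O(\delta^2)\quad(1\le\rho\le2.5),\qquad \dot K=O(\delta^2)\quad(1\le\rho\le1.6).\tag{5.1}$$

The symbolic calculus with $V^2\in C^{1/2}$ gives $|D|K_1w=T_{V^2}w_{xx}+O_{0.1}(\delta^3)$. By (2.2) and Lemma 4(b),
$$V^2w_{xx}-GK_1w=O_{0.1}(\delta^3).\tag{5.2}$$

Define
$$p=Mw_t,\qquad \zeta=K^{-1}MY_2,\qquad Z=(w+\zeta,p),\qquad Z^\flat=(w,p^\flat).$$
The corrector $\zeta$ carries out the integration by parts in time. By Proposition 7, (2.4) and (5.1),
$$|\zeta|_{1.6}+|\zeta_t|_{1.6}\lesssim\delta^3 .$$

Differentiate (3.1) in time, apply $M$, and use Lemma 5 and Proposition 7. The result is
$$Z_t=AZ+\mathfrak f,\qquad A=\begin{pmatrix}0&1\\-1&-J\end{pmatrix}H,\qquad H=\begin{pmatrix}K&0\\0&G\end{pmatrix},\tag{5.3}$$
where
$$\mathfrak f=\big(\zeta_t,\ -M\dot GF-M(V^2w_{xx}-GK_1w+Y_1)\big).$$

Let $\mathcal H^\theta=H_0^{1+3\theta/2}\times H_0^{1/2+3\theta/2}$, with norm $\|\cdot\|_\theta$. Fix
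$$\gamma=2/5,\qquad\text{so that}\qquad\mathcal H^\gamma=H_0^{1.6}\times H_0^{1.1}.$$
Give $\mathcal H^0$ the equivalent, time-dependent inner product $(X,X')=\langle HX,X'\rangle$. Let $A_0$ and $(\cdot,\cdot)_0$ be the corresponding objects for the fluid at rest. The two inner products differ by $O(\delta)$.

By Lemmas 3 and 6 and (5.1),
$$\|A-A_0\|_{\mathcal H^1\to\mathcal H^0}\lesssim\delta.\tag{5.4}$$
Thus $A:\mathcal H^1\to\mathcal H^0$ is an isomorphism. It is skew-symmetric for $(\cdot,\cdot)$, hence skew-adjoint. Its spectrum is uniformly separated from $0$, and interpolation gives
$$\||A|^\theta X\|_0\approx\|X\|_\theta\qquad(0\le\theta\le1).\tag{5.5}$$

We have $\dot A=AB+S$, where
$$B=H^{-1}\dot H,\qquad (SX,X')=-\langle\dot JGX_2,GX_2'\rangle .$$
The operator $B$ is symmetric and $S$ is skew. Their linear parts are
$$
\begin{aligned}
B_0X&=(0,\ M_0G'(0)[w]X_2),\\
(S_0X,X')_0&=-\int p^\flat_x\,(G_0X_2'\,\partial_xX_2-G_0X_2\,\partial_xX_2').
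\end{aligned}
$$
By (2.4), (5.1) and Lemma 6,
$$
\begin{aligned}
&B_0=O(\delta),\quad B-B_0=O(\delta^2)&&\text{as operators on }\mathcal H^0\text{ and on }\mathcal H^\gamma,\\
&(S_0\cdot,\cdot)_0=O(\delta),\quad(S\cdot,\cdot)-(S_0\cdot,\cdot)_0=O(\delta^2)&&\text{as forms on }\mathcal H^{1/2}.
\end{aligned}\tag{5.6}
$$
Finally, $p=-F-MN$. With (5.2) and Proposition 7, this gives
$$\|Z-Z^\flat\|_\gamma\lesssim\delta^2,\qquad\|\mathfrak f-B_0Z^\flat\|_\gamma\lesssim\delta^3.\tag{5.7}$$

## 6. The energy estimate

Let $\Theta(t)=|\eta(t)|_{3.1}+|w(t)|_{1.6}$. Note that $\Theta\approx\|Z^\flat\|_\gamma$.

**Proposition 8.** *If (2.1) holds on $[0,T]$, then for $0\le t\le T$,*
$$\Theta(t)^2\lesssim\Theta(0)^2+\|v_0\|_{L^2}^2+\delta^3+\delta^4t .$$

*Proof.*

**Step 1: nonresonance.** The eigenvalues of $A_0$ are $\pm i\Lambda(k)$, $k\ne0$, where
$$\Lambda(k)=\sqrt{|k|\tanh(d|k|)(g+\sigma k^2)}.$$
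There is an integer $k_0$ such that, for nonzero $k_i$ with $k_1+k_2+k_3=0$ and for all signs,
$$|\Lambda(k_1)\pm\Lambda(k_2)\pm\Lambda(k_3)|\gtrsim k_{\min}k_{\max}^{1/2}\qquad\text{if }k_{\max}>k_0.\tag{6.1}$$
Indeed, the $|k_i|$ are $m$, $l$ and $l+m$, with $1\le m\le l$. As $l\to\infty$, uniformly in $m$,
$$\Lambda(l+m)-\Lambda(l)\ge(\tfrac32-o(1))\,m\sqrt{\sigma l},\qquad\Lambda(m)\le(1+o(1))\,m\sqrt{\sigma l}.$$

**Step 2: the energy.** Let $\lambda_j=2^j$ for $j\ge1$, and define
$$\varphi(\mu)=\sum_{j\ge1}\nu_j\frac{\mu^2}{\lambda_j^2+\mu^2}.$$
Take $\nu_j=\lambda_j^{2\gamma}$ for $j>2k_0$. Choose real $\nu_1,\dots,\nu_{2k_0}$ so that
$$\varphi=\varphi'=0\quad\text{at }\pm\Lambda(1),\dots,\pm\Lambda(k_0).\tag{6.2}$$
This is possible by Hermite interpolation. Over its common denominator, $\sum_{j\le2k_0}\nu_j/(\lambda_j^2+x)$ can have any numerator of degree less than $2k_0$.

For $\lambda=\lambda_j$, put
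$$R=(\lambda-A)^{-1},\qquad Q=1-\lambda R=-AR .$$
Their adjoints are obtained by replacing $A$ with $-A$. Define $R_0,Q_0$ in the same way from $A_0$. The energy is
$$E=\sum_j\nu_j(QZ,QZ).$$

Since $0<2\gamma<1$, the spectral theorem and (5.5) give
$$\sum_j\lambda^{2\gamma}\|QX\|_0^2\approx\|X\|_\gamma^2,\qquad\sum_j\lambda^{2\gamma+1}\|RX\|_{1/2}^2\lesssim\|X\|_\gamma^2.\tag{6.3}$$
In particular,
$$|E|\lesssim\|Z\|_\gamma^2,\qquad\|Z\|_\gamma^2\lesssim E+C\|Z\|_0^2.\tag{6.4}$$
The identity $R-R_0=R(A-A_0)R_0$ and (5.4) give
$$\|(Q-Q_0)X\|_0+\lambda^{1/2}\|(R-R_0)X\|_{1/2}\lesssim\delta\|Q_0X\|_0.\tag{6.5}$$
The bounds (6.3) and (6.5) also hold for the adjoints.

**Step 3: the derivative of $E$.** We have $Q+Q^*=2Q^*Q$, so $(QZ,QZ)=(QZ,Z)$. Also $\dot Q=-\lambda R\dot AR$ and $(QZ,QAZ)=0$. Hence
$$\frac d{dt}(QZ,Z)=(QZ,BZ)+2(QZ,Q\mathfrak f)-\lambda\big((AB+S)RZ,R^*Z\big).$$
Since $AR^*=Q^*$,
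$$-\lambda(ABRZ,R^*Z)=(B(Z-QZ),Q^*Z).$$
Therefore
$$\frac{dE}{dt}=\sum_j\nu_j\Big[2\big(QZ,Q(\mathfrak f+BZ)\big)-(BQZ,Q^*Z)-\lambda(SRZ,R^*Z)\Big].$$
The series is absolutely and boundedly convergent by (5.6) and (6.3). This justifies the termwise differentiation after integration in time.

Now replace each factor by its leading part. By (5.6), (5.7), (6.3), (6.5) and Cauchy–Schwarz in $j$, each replacement costs $O(\delta^4)$. Thus
$$\frac{dE}{dt}=\mathcal C+O(\delta^4),\tag{6.6}$$
where
$$\mathcal C=\sum_j\nu_j\Big[4(Q_0B_0Z^\flat,Q_0Z^\flat)_0-(B_0Q_0Z^\flat,Q_0^*Z^\flat)_0-\lambda(S_0R_0Z^\flat,R_0^*Z^\flat)_0\Big].$$
This is a translation-invariant cubic form in $(\eta,w)$ alone.

**Step 4: the symbol of $\mathcal C$.** Set
$$u_k^\pm=|k|^{1.6}\big(\hat w_k\pm i\Lambda(k)\hat\eta_k\big),\qquad k\ne0,$$
so that $\|u\|_{\ell^2}\approx\Theta$. We claim that
$$\mathcal C=\sum_{\iota\in\{\pm\}^3}\ \sum_{k_1+k_2+k_3=0}m_\iota(k)\,u_{k_1}^{\iota_1}u_{k_2}^{\iota_2}u_{k_3}^{\iota_3},$$
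with
$$|m_\iota(k)|\lesssim k_{\min}^{-0.1}k_{\max}^{-1/2},\qquad m_\iota(k)=0\ \text{ if }k_{\max}\le k_0.\tag{6.7}$$

Expand $Z^\flat$ in Fourier eigenvectors of $A_0$, and extend the forms sesquilinearly. Let $X,X'$ be two components, with eigenvalues $i\mu,i\mu'$. The last two terms of $\mathcal C$ carry the weights
$$\frac{\mu\mu'}{(\lambda-i\mu)(\lambda-i\mu')},\qquad\frac{-\lambda}{(\lambda-i\mu)(\lambda-i\mu')}.$$
These weights are symmetric in $\mu,\mu'$. Each of the two terms is real, $B_0$ is Hermitian, and $S_0$ is skew-Hermitian. So only the real part of the first weight and the imaginary part of the second contribute.

Let $\psi(\mu)=\varphi(\mu)/\mu$, and write $\varphi[\mu,\mu']$ and $\psi[\mu,\mu']$ for divided differences, with the derivative on the diagonal. Summing in $j$ gives
$$\mathcal C=\sum_{X,X'}\Big[\big(4\varphi(\mu')+\mu\mu'\psi[\mu,\mu']\big)(B_0X,X')_0-i\varphi[\mu,\mu'](S_0X,X')_0\Big].$$
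By (6.2), both coefficients vanish when $k_{\max}\le k_0$.

Let $k_1$ be the frequency of the factor $w$ in $B_0$, or of $p^\flat$ in $S_0$. Then $\mu_*=\max(|\mu|,|\mu'|)\approx k_{\max}^{3/2}$. Summing the absolute values of the weights shows that the two coefficients are bounded respectively by
$$\mu_*^{2\gamma}\approx k_{\max}^{1.2},\qquad\mu_*^{2\gamma-1}\approx k_{\max}^{-0.3}.$$

In terms of $u$, the coefficient $\hat w_k$ carries a factor $|k|^{-1.6}$, and $\hat p^\flat_k$ carries a factor $O(|k|^{-1.1})$. By (2.5) with $\ell=1.6$, the $B_0$ term has symbol
$$O\big(k_{\max}^{-0.4}|k_2k_3|^{-0.1}\big).$$
The $S_0$ term has symbol
$$O\big(k_{\max}^{-0.3}|k_1k_2k_3|^{-0.1}\big).$$
Two of the $|k_i|$ are comparable to $k_{\max}$, so (6.7) follows.

**Step 5: the normal form.** By (3.1) and Lemma 3,
$$w_t+\Lambda(D)^2\eta=-N-G'(0)[\eta]F+O_{0.1}(\delta^3).$$
The first two terms on the right are $O_{0.6}(\delta^2)$. For the second, use (2.5) with $\ell=3.1$. Consequently,
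$$\dot u_k^\pm=\pm i\Lambda(k)u_k^\pm+|k|\,r_k+|k|^{3/2}r_k',\qquad\|r\|_{\ell^2}\lesssim\delta^2,\quad\|r'\|_{\ell^2}\lesssim\delta^3.\tag{6.8}$$
By Young's inequality, a trilinear form with symbol $O(k_{\min}^{-0.6})$ is bounded on $\ell^2\times\ell^2\times\ell^2$.

Split the sum defining $\mathcal C$ into two regions. Where $k_{\max}>\delta^{-2}k_{\min}$, (6.7) gives $|m_\iota|\lesssim\delta k_{\min}^{-0.6}$. This region contributes $O(\delta^4)$.

For the other region, let $\Phi_\iota=\sum_i\iota_i\Lambda(k_i)$ and define
$$\mathcal N=\operatorname{Re}\sum_\iota\ \sum_{k_0<k_{\max}\le\delta^{-2}k_{\min}}\frac{m_\iota(k)}{i\Phi_\iota(k)}\,u_{k_1}^{\iota_1}u_{k_2}^{\iota_2}u_{k_3}^{\iota_3}.$$
By (6.1), its symbol is $O(k_{\min}^{-1.1}k_{\max}^{-1})$. Thus $|\mathcal N|\lesssim\delta^3$.

Differentiate $\mathcal N$ using (6.8). The linear terms reproduce the part of $\mathcal C$ in this region. The terms containing $r$ have symbol $O(k_{\min}^{-1.1})$, so they are $O(\delta^4)$. The terms containing $r'$ have symbol
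$$O(k_{\min}^{-1.1}k_{\max}^{1/2})=O(\delta^{-1}k_{\min}^{-0.6}),$$
so they are also $O(\delta^4)$. With (6.6), we conclude that
$$\Big|\frac d{dt}(E-\mathcal N)\Big|\lesssim\delta^4 .$$

**Step 6: low frequencies.** Integrate in time and use (6.4) and (5.7):
$$\Theta(t)^2\lesssim\Theta(0)^2+\delta^3+\delta^4t+|w(t)|_1^2+|\eta(t)|_{2.5}^2 .$$
By interpolation, the last two terms are at most a small multiple of $\Theta(t)^2$ plus $C(|w|_{-1/2}^2+|\eta|_1^2)$.

The identity $\langle w,\chi\rangle=\int_\Omega v\cdot\nabla\mathcal E\chi$ gives $|w|_{-1/2}\lesssim\|v\|_{L^2}$. Conservation of the physical energy
$$\frac12\int_\Omega|v|^2+\int\Big(\frac g2\eta^2+\sigma\big(\sqrt{1+\eta_x^2}-1\big)\Big)$$
gives
$$\|v(t)\|_{L^2}+|\eta(t)|_1\lesssim\|v_0\|_{L^2}+|\eta_0|_1.\tag{6.9}$$
The proposition follows. ∎

## 7. Persistence of smoothness

**Proposition 9.** *A smooth solution satisfying (2.1) on $[0,T)$, with $T<\infty$, extends smoothly past $T$.*

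*Proof.* In this proof, constants may depend on $T$, on the initial data, and on the integer $n$ below.

**The velocity is Lipschitz.** Transfer $\Delta\Psi=\omega$ to a flat strip by the conformal map of Lemma 4. The boundary data are bounded in $C^{2.1}$, and $\|\omega\|_{L^\infty}$ is conserved. The usual logarithmic estimate gives
$$\|\nabla v\|_{L^\infty}\lesssim\log(e+\|\nabla\omega\|_{L^\infty}).$$
Since $|D_t\nabla\omega|\le|\nabla v||\nabla\omega|$, both $\nabla\omega$ and $\nabla v$ are bounded on $[0,T)$.

**Interior estimates.** Now flatten the domain by $y=z+(1+z/d)\eta$, and mark pulled-back functions with a tilde. Fix an integer $n\ge3$, put $m=n-\frac12$, and set
$$U=1+|\eta|_{m+3/2}+|w|_m+\|\tilde\omega\|_{H^{n-1}}.$$

The coefficient matrix $\mathbf A$ of the flattened Laplacian is bounded in $W^{1,\infty}$ and is $O(U)$ in $H^n$. For $u=\tilde\Psi$ or $u=\tilde q$, the standard tame elliptic estimate reads
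$$\|u\|_{H^{n+1}}\lesssim\|\operatorname{div}(\mathbf A\nabla u)\|_{H^{n-1}}+\big|u|_{z=0}\big|_{n+1/2}+U\|u\|_{W^{1,\infty}}.$$
It follows by commuting with $\partial_x^n$, applying Moser's inequalities, and recovering normal derivatives from the equation. Applying it first to $\tilde\Psi$ and then to $\tilde q$ gives
$$\|\tilde v\|_{H^n}+|V|_m+|a|_m\lesssim U.$$

The function $\tilde\omega$ is transported by the field
$$\big(\tilde v_1,\ (\tilde v_2-y_t-\tilde v_1y_x)/y_z\big).$$
This field is tangent to both boundaries, bounded in $W^{1,\infty}$, and $O(U)$ in $H^{n-1}$. Since $\nabla\tilde\omega$ is bounded,
$$\frac d{dt}\|\tilde\omega\|_{H^{n-1}}^2\lesssim U^2.\tag{7.1}$$

**Surface estimates.** We use a symmetrizer as in [ABZ]. Since $\eta_x$ is bounded in $C^{3/2}$, Bony's paralinearization theorem [BCD] gives
$$\frac{\eta_x}{\sqrt{1+\eta_x^2}}=T_c\eta_x+O_{m+2}(U).$$
The functions $w_x$ and $\eta_{xx}$ are bounded. Using Lemma 4(b), equation (3.1) becomes
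$$w_t+2T_Vw_x+\mathcal L\eta=O_m(U),\qquad\mathcal L=-\sigma|D|\partial_xT_c\partial_x+T_{V^2}\partial_x^2 .$$

Let $\mathcal L^\sharp=\frac12(\mathcal L+\mathcal L^*)$, and let $\mathcal S=T_\beta|D|^m$ with $\beta=c^{n/3}$. The functions $c,\beta$ are bounded in $C^{3/2}$, and $V$ is Lipschitz. Modulo operators of order $3/2$, the symbols of $\mathcal L$ and $\mathcal L^\sharp$ are
$$\sigma c|\xi|^3-2i\sigma c_x\xi|\xi|-V^2\xi^2,\qquad\sigma c|\xi|^3-\tfrac32i\sigma c_x\xi|\xi|-V^2\xi^2 .$$
Modulo order $m+\frac32$, the operator $\mathcal S\mathcal L-\mathcal L^\sharp\mathcal S$ therefore has symbol
$$-i\sigma\xi|\xi|^{m+1}\big((m+\tfrac12)\beta c_x-3c\beta_x\big)=0 .$$
Also, $[\mathcal S,T_V\partial_x]$ has order $m$, and the symmetric part of $T_V\partial_x$ has order $0$.

Since $c_t$ is bounded and (3.3) holds, $\dot{\mathcal S}$ has order $m$ and $\dot{\mathcal L}^\sharp$ has order $3$. It follows that
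$$\frac d{dt}\Big(|\mathcal Sw|_0^2+\langle\mathcal L^\sharp\mathcal S\eta,\mathcal S\eta\rangle\Big)\lesssim U^2.\tag{7.2}$$

By ellipticity, Gårding's inequality and interpolation, the sum of the energies in (7.1) and (7.2), plus a large constant, is comparable to $U^2$. Gronwall's inequality bounds $U$ on $[0,T)$ for every $n$. The solution therefore has a smooth limit at time $T$, and the local theory continues it. ∎

## 8. Proofs of the main results

**Proof of Theorem 1.** Let $\delta=C_1\varepsilon$, with $C_1$ large. Suppose that the smooth solution exists on $[0,T]$ and that $\Theta\le\delta/2$ there. By (6.9) and conservation of $\|\omega\|_{L^{100}}$, assumption (2.1) holds. Proposition 8 gives
$$\Theta(t)^2\le C(\varepsilon^2+\delta^3+\delta^4t),$$
with $C$ independent of $C_1$.

Choose $C_1^2\ge48C$, and then choose $\varepsilon_0$ and $c_0$ small. For $t\le c_0\varepsilon^{-2}$, the right side is at most $\delta^2/16$. This improves the assumption to $\Theta\le\delta/4$.

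By continuity and Proposition 9, the smooth solution exists on $[0,c_0\varepsilon^{-2}]$. The bound (1.4) follows from (2.7). Negative times follow from reversibility. ∎

**Proof of Corollary 2.**

1. Rescale the period used in [HLY] to $2\pi$. Theorem 1 applies to the data $(0,\varepsilon v_*)$. Evaluate (1.2) at $T\approx\varepsilon^{-2}$.

2. The pair $(\eta,\sigma^{-1/2}v)(t/\sqrt\sigma)$ solves (1.1) with surface tension $1$. Its data have size $O(\sigma^{-1/2})$, so its lifespan is $\gtrsim\sigma$. Undo the scaling.

3. Mollify $\eta_0$, $\Psi_0|_\Gamma$ and the zero extension of $\omega_0$, and solve the Dirichlet problem for the stream function. This gives smooth data of size $O(\varepsilon)$ that converge to the given data.

   By Theorem 1 and (2.7), the corresponding $\tilde v$, $\partial_t\tilde v$ and $\tilde P$ are bounded in $L^\infty_tW^{1,100}$, $L^\infty_tL^4$ and $L^\infty_tW^{1,4}$ respectively. The surfaces are bounded in $L_t^\infty H^{3.1}\cap W_t^{1,\infty}H^{1.6}$.

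   Along a subsequence, $\tilde v$ converges uniformly and $\eta$ converges in $C_tC^2$. The derivatives $\nabla\tilde v$, $\partial_t\tilde v$ and $\nabla\tilde P$ converge weakly. This suffices to pass to the limit in (1.1). ∎
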